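# The Göttsche–Shende conjectures and the missing series in the Göttsche–Yau–Zaslow formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Göttsche–Shende vanishing conjecture and the refined Göttsche–Yau–Zaslow formula for every smooth projective surface. We prove that the Göttsche–Shende invariants, defined by χ_y-genera of relative Hilbert schemes, equal the Block–Göttsche tropical counts in the conjectured range. On rational surfaces we identify them with Gromov–Witten series with a lambda class. Finally, we give closed formulas for the two universal series $B_1,B_2$, which had remained unidentified even for the classical count of nodal curves.

## 1. Introduction

Let $S$ be a smooth complex projective surface with canonical class $K$. Let $L$ be a line bundle and put $g=1+L(L+K)/2$. Let $\mathcal C^{[n]}$ be the relative Hilbert scheme of $n$ points on the curves of a linear system $\mathbb P^\delta\subset|L|$. Göttsche and Shende [GS1] define $N^i_\delta(y)$ by

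$$G_\delta:=\sum_{n\ge0}\chi_{-y}(\mathcal C^{[n]})z^n=\sum_{i\ge0}N^i_\delta(y)\,z^i\big((1-z)(1-zy)\big)^{g-1-i}.\tag{1}$$

Suppose that the curves are reduced and all $\mathcal C^{[n]}$ are smooth, as happens when $L$ is $\delta$-very ample and $\mathbb P^\delta$ is general. Then $G_\delta$ is given by tautological integrals over the Hilbert schemes $S^{[n]}$; see (5) below. As in [GS1], these integrals define $N^i_\delta$ for all $(S,L,\delta)$. Put $\bar N^\delta=y^{-\delta}N^\delta_\delta$. For $\delta$-very ample $L$, the number of $\delta$-nodal curves in a general $\mathbb P^\delta$ is $\bar N^\delta(1)$ [KST].

Write $[n]=(y^{n/2}-y^{-n/2})/(y^{1/2}-y^{-1/2})$, $D=q\,d/dq$, and

$$t=\widetilde{DG}_2=\sum_{n\ge1}\frac{[n]^2q^n}{(1-q^n)^2},\qquad \widetilde\Delta=q\prod_{n\ge1}(1-q^n)^{20}(1-yq^n)^2(1-y^{-1}q^n)^2 .$$

### Previous results

Göttsche and Shende conjectured Theorem A below. They proved it when $K$ is numerically trivial [GS1, GS2] and checked the product formula modulo $q^{11}$. At $y=1$ it is Göttsche's conjecture [Gö], proved in [Tz, KST].

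They and Block [GS1, BG] also conjectured that $\bar N^\delta$ equals the refined tropical count. This was known for $\mathbb P^2$ with $\delta\le10$ [BG], and in genus one cases by motivic integration [NPS]. Multiplicativity of the tropical counts was known for $\mathbb P^2$ and ruled surfaces [GK].

Bousseau [Bou] identified the tropical counts with logarithmic Gromov–Witten series. He asked whether the Göttsche–Shende invariants have such a description on more general surfaces, and noted that they do on K3 and abelian surfaces. Maulik and Ranganathan [MR] converted his series into unrefined stable pair series, leaving the χ_y interpretation conjectural.

The series $B_1,B_2$ could be computed term by term [Gö] or as sums over graphs [LO], but no closed formula was known, even at $y=1$. Kleiman [Kl] calls finding them "problem number one", and the recent survey [BD] still lists them as unknown.

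### New results

**Theorem A.** *For all $(S,L,\delta)$ we have $N^i_\delta=0$ for $i>\delta$. There are universal series $B_1(y,q),B_2(y,q)$ such that*

$$\sum_{\delta\ge0}\bar N^\delta t^\delta=\frac{(t/q)^{\chi(L)}B_1^{K^2}B_2^{LK}}{(\widetilde\Delta\,Dt/q^2)^{\chi(\mathcal O_S)/2}}.\tag{2}$$

For rational $S$ and $k=\chi(L)-1-\delta\ge0$, put

$$\mathrm{GW}_a=\int_{[\overline M^\bullet_{a,k}(S,L)]^{\rm vir}}(-1)^{a-g+\delta}\lambda_{a-g+\delta}\prod_{j=1}^k\mathrm{ev}_j^*(\mathrm{pt}).$$

The domains have arithmetic genus $a$ and may be disconnected, with no connected component contracted.

**Theorem B.** *Let $S$ be rational and $H^{>0}(S,L)=0$. Suppose that the nonreduced curves have codimension $>\delta$ in $|L|$. Then*

$$\sum_a\mathrm{GW}_a\,u^{2a-2-LK}=\bar N^\delta(e^{iu})\,\big(2\sin\tfrac u2\big)^{L^2-2\delta}.$$

For toric $S$, let $N^\delta_{\rm trop}(y)$ be the Block–Göttsche count of possibly reducible tropical curves of degree $L$ through $\dim|L|-\delta$ general points. Ends have weight one, and a vertex of multiplicity $n$ contributes $[n]$.

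**Theorem C.** *Let $S$ be toric, $L\ne\mathcal O_S$ nef, and $\delta\le\dim|L|$. Suppose that the nonreduced curves, and the curves containing a toric divisor of negative self-intersection, have codimension $>\delta$ in $|L|$. Then $\bar N^\delta=N^\delta_{\rm trop}$.*

The hypothesis holds for every $\delta$-very ample $L$ ([KST, Prop. 2.1] and [BG, §2.1]). It also holds for $(\mathbb P^2,\mathcal O(d))$ when $\delta\le2d-2$. Theorem C concerns total counts; we do not address the curve-by-curve conjecture of [NPS].

For the last theorem let $y=e^{iu}$ with $0\le u\le\pi$, and let $r=q^{1/2}>0$ be small. On the circle $\mathbb R/2\pi\mathbb Z$ define

$$X(\varphi)=\sum_{n\ge1}\frac{[n]\,r^{n-1}}{n(1-q^n)}\sin n\varphi,\qquad E(\varphi)=2\sum_{n\ge1}\frac{r^n}{1-q^n}\sin n\varphi .$$

Since $X=\sin\varphi+O(r)$, it has two critical points $\pm\varphi_0$, with $\varphi_0$ near $\pi/2$. There is an analytic involution $\iota\varphi=\pi-\varphi+O(r)$ with $X\circ\iota=X$. Put

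$$Y(\varphi)=\frac{E(\iota\varphi-u/2)-E(\varphi-u/2)}{2r\sin(u/2)},\qquad \ell_n=\int_0^{2\pi}e^{-in\varphi}\log|Y(\varphi)|\,\frac{d\varphi}{2\pi}.$$

At $u=0$ we take the limit, which is $Y(\varphi)=X'(\varphi)-X'(\iota\varphi)$.

**Theorem D.** *The series $B_1,B_2$ converge for small $q$, and*

$$B_2=e^{\ell_0},\qquad B_1=\frac{(\widetilde\Delta/q)^{1/24}}{2^{1/4}\,|X''(\varphi_0)|^{1/12}}\exp\left(-\frac12\sum_{n\ge1}\Big(n\,\frac{1+q^n}{1-q^n}\,|\ell_n|^2-\frac1{2n}\Big)\right).$$

Expanding these formulas gives the following, in agreement with the tables in [Gö, BG]:

- For general $y$: $B_1=1-q+\cdots$ and $B_2=1+(y+3+y^{-1})q+\cdots$.
- For $y=1$: $B_1=1-q-5q^2+\cdots$ and $B_2=1+5q+2q^2+\cdots$.
- For $y=-1$: $B_1=1-q-q^2-q^3+\cdots$ and $B_2=1+q+2q^2-q^3+4q^4+2q^5+\cdots$.

All four theorems rest on a duality exchanging the variable $z$, which counts points, with the variable $y$ of the genus. It is suggested by the conjectural duality of Nekrasov and Okounkov [NO] between the threefolds $\mathrm{Tot}(K)$ and $S\times\mathbb C$. Its proof uses Macdonald polynomials in the manner of Göttsche and Mellit [GM].

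## 2. The duality

Write $\Lambda_vV=\sum v^j\Lambda^jV$. Let $T,\Omega,\omega$ be the tangent, cotangent and canonical bundles of $S^{[n]}$. Define series in $\mathbb Z[x][[y,z]]$ by

$$\mathcal Z=\sum_nz^n\chi\Big(S^{[n]},\frac{\Lambda_{-y}\Omega\otimes\Lambda_{-x}L^{[n]\vee}}{\Lambda_{-xy}L^{[n]\vee}}\Big),\qquad 
\mathcal Z^\vee=\sum_ny^n\chi\Big(S^{[n]},\frac{\omega\otimes\Lambda_{-z}T\otimes\Lambda_{-x}L^{[n]\vee}}{\Lambda_{-xz}(L\otimes K)^{[n]\vee}}\Big).$$

**Theorem 2.1.** *For every $(S,L)$,*

$$\mathcal Z=\Big(\frac{1-y}{1-z}\Big)^{\chi(\mathcal O_S)}\frac{(1-xz)^{\chi(L^{-1})}}{(1-xy)^{\chi(L)}}\;\mathcal Z^\vee .$$

We first prove a version on $\mathbb C^2$. Let $t_1,t_2$ be the characters of the coordinates, let $*$ invert them, and put $M=(1-t_1)(1-t_2)$. At the fixed point indexed by a partition $\lambda$, the tautological and cotangent bundles have characters

$$V_\lambda=\sum_{\square\in\lambda}t^\square,\qquad \Omega_\lambda=\sum_{\square\in\lambda}\big(t_1^{a+1}t_2^{-l}+t_1^{-a}t_2^{l+1}\big).$$

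Here $a,l$ are the arm and leg of the box, and $t^\square=t_1^{j-1}t_2^{i-1}$ for the box in row $i$ and column $j$. With $A_\lambda=1-MV_\lambda$, we have the standard identities

$$\Omega_\lambda=t_1t_2\,\Omega_\lambda^*=t_1t_2(1-A_\lambda A_\lambda^*)/M.$$

Hence

$$Q_\lambda:=\Omega_\lambda-xV_\lambda^*=\frac{t_1t_2}{M}\big(1-x-(A_\lambda-x)A_\lambda^*\big).\tag{3}$$

Let $\operatorname{Exp}$ be the plethystic exponential. It takes sums to products and a monomial $v$ to $(1-v)^{-1}$.

**Proposition 2.2.** *The following series is symmetric in $z$ and $w$:*

$$\mathcal F(z,w)=\operatorname{Exp}\Big[\frac{w(1-x)}M\Big]\sum_\lambda z^{|\lambda|}\operatorname{Exp}\Big[\Big(1-\frac w{t_1t_2}\Big)Q_\lambda\Big].$$

*Proof.* By (3),

$$\mathcal F=\sum_\lambda z^{|\lambda|}\operatorname{Exp}[Q_\lambda]\operatorname{Exp}\big[w(A_\lambda-x)A_\lambda^*/M\big].\tag{4}$$

Put $\pi_\mu=\prod_{\square\in\mu}(-t^\square)$. We use three identities for the modified Macdonald polynomials $\widetilde H_\mu$ [GHT].

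- Cauchy identity: $\operatorname{Exp}[-w\mathsf{XY}/M]=\sum_\mu w^{|\mu|}\pi_\mu^{-1}\operatorname{Exp}[\Omega_\mu]\,\widetilde H_\mu[\mathsf X]\widetilde H_\mu[\mathsf Y]$.
- Macdonald–Koornwinder duality: $s_{\lambda\mu}(x):=\widetilde H_\mu[x-A_\lambda]\big/\prod_{\square\in\mu}(x-t^\square)$ is symmetric in $\lambda,\mu$.
- Inversion: $\widetilde H_\mu[\mathsf X;t_1,t_2]=\pi_\mu\widetilde H_\mu[-\mathsf X;t_1^{-1},t_2^{-1}]$.

The third gives $\widetilde H_\mu[A_\lambda^*]=s_{\lambda\mu}(0)^*$. Apply the first to (4) with $\mathsf X=x-A_\lambda$ and $\mathsf Y=A_\lambda^*$. Since $\pi_\mu^{-1}\prod(x-t^\square)=\operatorname{Exp}[-xV_\mu^*]$, we get

$$\mathcal F=\sum_{\lambda,\mu}z^{|\lambda|}w^{|\mu|}\operatorname{Exp}[Q_\lambda]\operatorname{Exp}[Q_\mu]\,s_{\lambda\mu}(x)\,s_{\lambda\mu}(0)^*.$$

This is symmetric. ∎

*Proof of Theorem 2.1.* By Riemann–Roch and [EGL, Thm 4.1], each coefficient on either side is a universal polynomial in $L^2,LK,K^2,c_2$, also for disconnected surfaces. The Chern numbers of disjoint unions of toric pairs are Zariski dense, so it suffices to treat these.

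Apply Proposition 2.2 at each torus fixed point $P$ of $S$, with $w=yt_1t_2$ and with $x$ replaced by $x/L_P$. Multiply the results. By localization, the sums over partitions on the two sides give $\mathcal Z$ and $\mathcal Z^\vee$. For the latter we use $K_P=t_1t_2$, $\det\Omega_\lambda=(t_1t_2)^{|\lambda|}$ and $\Omega_\lambda/t_1t_2=\Omega_\lambda^*$.

By localization on $S$ and Serre duality, the nonequivariant limits of the two prefactors are

$$\operatorname{Exp}[y\chi(\mathcal O_S)-xy\chi(L)]\quad\text{and}\quad\operatorname{Exp}[z\chi(\mathcal O_S)-xz\chi(L^{-1})].\qquad∎$$

## 3. Proof of Theorem A

The scheme $\mathcal C^{[n]}$ is the zero locus of a section of $L^{[n]}\boxtimes\mathcal O(1)$ on $S^{[n]}\times\mathbb P^\delta$. The tautological expression for $G_\delta$ is therefore

$$G_\delta=\chi\big(\mathbb P^\delta,\Lambda_{-y}\Omega_{\mathbb P^\delta}\otimes\mathcal Z|_{x=\mathcal O(-1)}\big)=\operatorname*{Res}_{h=0}\frac{(1-xy)^{\delta+1}\,\mathcal Z}{(1-y)(1-x)^{\delta+1}}\Big|_{x=e^{-h}}dh.\tag{5}$$

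By Theorem 2.1, the coefficient of each power of $y$ in $G_\delta$ is a rational function of $z$. We expand it at $z=1$ by putting $z=e^{-m}$ and $h=ms$.

Let $\tau_j,l_i,l_i'$ be the Chern roots of $T$, $L^{[n]}$ and $(L\otimes K)^{[n]}$. The coefficient of $y^n$ in $\mathcal Z^\vee$ is

$$\int_{S^{[n]}}\operatorname{td}(T)\operatorname{ch}(\omega)\prod_{j=1}^{2n}(1-e^{\tau_j-m})\prod_{i=1}^n\frac{1-e^{-ms-l_i}}{1-e^{-m-ms-l_i'}}.$$

This is unchanged if we multiply all Chern roots by $m$ and divide the integral by $m^{2n}$. Hence it lies in $\mathbb Q[[m,s]]$, and the value of $\mathcal Z^\vee$ at $m=0$ is

$$\mathcal Y(y,s)=\sum_ny^n\int_{S^{[n]}}c(\Omega)\prod_{i=1}^n\frac{s+l_i}{1+s+l_i'}.$$

Since $\chi(L^{-1})-\chi(\mathcal O_S)=g-1$, we obtain, coefficientwise in $y$,

$$G_\delta=m^{g-1-\delta}\Big((1-y)^{\chi(\mathcal O_S)-\chi(L)+\delta}\operatorname*{Coeff}_{s^\delta}\big[(1+s)^{\chi(L^{-1})}\mathcal Y\big]+O(m)\Big).\tag{6}$$

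Suppose first that $L$ is sufficiently positive relative to $\delta$. Then $N^i_\delta=0$ for $i>g$ ([GS1, §3]; see [BG, §2.1]). Let $i$ be the largest index with $N^i_\delta\neq0$. By (1),

$$G_\delta=m^{g-1-i}\big(N^i_\delta\,(1-y)^{g-1-i}+O(m)\big).$$

Comparison with (6) gives $i\le\delta$. Comparing coefficients of $m^{g-1-\delta}$ then gives

$$N_\delta^\delta\,(1-y)^{L^2-2\delta}=\operatorname*{Coeff}_{s^\delta}\big[(1+s)^{\chi(L^{-1})}\mathcal Y(y,s)\big].\tag{7}$$

For arbitrary $L$, replace $L$ by $L\otimes A^j$ with $A$ ample. The vanishing and (7) are coefficientwise polynomial identities in $j$. They hold for large $j$, hence for $j=0$.

The series $\mathcal Y$ is universal and multiplicative under disjoint unions. Its logarithm is therefore linear in the four Chern numbers [EGL, Thm 4.2]. By (7), so is $\log\sum\bar N^\delta t^\delta$. Formula (2) holds for K3 and abelian surfaces [GS2], and this determines the factors with exponents $\chi(L)$ and $\chi(\mathcal O_S)$. The other two factors define $B_1$ and $B_2$. ∎

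## 4. Proof of Theorem B

Let $\mathbb C^*$ act on $S\times\mathbb C$ with tangent character $\mathfrak t$ on the second factor, and put $c_1(\mathfrak t)=-m$. Consider the equivariant stable pair and Gromov–Witten series of class $L$, with $k$ primary insertions of $[\mathrm{pt}\times\mathbb C]$. We weight a pair $\mathcal O\to F$ by $(-y)^{\chi(F)}$ and a map of genus $a$ by $u^{2a-2}$.

The equivariant correspondence for toric threefolds ([MOOP], [MPT, Thm 21]) states that

$$y^{LK/2}Z_{\rm PT}=(-iu)^{-LK}Z_{\rm GW},\qquad y=e^{iu}.\tag{8}$$

Every smooth rational surface is deformation equivalent to a toric one, so (8) holds for our $S$. Localization on the Gromov–Witten side gives

$$Z_{\rm GW}=(-m)^{g-\delta-1}\sum_a\mathrm{GW}_a\,u^{2a-2}.$$

We compute $Z_{\rm PT}$ following Kool and Thomas [KT]. The fixed locus maps to $|L|$ by taking the support cycle. By Grothendieck–Riemann–Roch, each insertion is the pullback of the hyperplane class $h$. Represent $h^k$ by a general $\mathbb P^\delta$. By hypothesis it lies in the open set of reduced curves.

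A fixed pair with reduced support cycle is scheme-theoretically supported on $S\times0$. Over this open set, the fixed locus with $\chi(F)=n+1-g$ is therefore the relative Hilbert scheme [PT, App. B]. It has the expected dimension $\dim|L|+n$. Its virtual class is thus its fundamental class, which is cut out by $L^{[n]}\boxtimes\mathcal O(1)$.

On $S$, the universal complex $I=[\mathcal O\to F]$ is the derived dual of $\mathcal I_Z\otimes L\boxtimes\mathcal O(1)$, where $Z$ is the universal subscheme [KT]. The virtual tangent space on the threefold is $\chi(\mathcal O,F)+\chi(F,\mathcal O)-\chi(F,F)$. Its moving part is

$$\mathfrak t\big(\chi_S(I,I)-\chi_S(\mathcal O,I)\big)=\mathfrak t\Big(\chi(\mathcal O_S)-T-\chi(L^{-1})\,\mathcal O(-1)+(L\otimes K)^{[n]\vee}(-1)\Big).$$

The inverse Euler class of this is

$$(-1)^{n+g-1}m^{g-1}(1+h/m)^{\chi(L^{-1})}\,\frac{\prod_j(m-\tau_j)}{\prod_i(m+h+l_i')}.$$

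Multiply by $\prod_i(h+l_i)$, integrate over $S^{[n]}\times\mathbb P^\delta$, and sum over $n$. Using (7), we get

$$Z_{\rm PT}=y^{1-g}m^{g-1-\delta}\operatorname*{Coeff}_{s^\delta}\big[(1+s)^{\chi(L^{-1})}\mathcal Y\big]=y^{1-g}m^{g-1-\delta}N^\delta_\delta\,(1-y)^{L^2-2\delta}.$$

The left side of (8) is therefore $m^{g-1-\delta}\bar N^\delta(-2i\sin\frac u2)^{L^2-2\delta}$. Since $L^2-2\delta=2(g-\delta-1)-LK$, the signs match and Theorem B follows. ∎

## 5. Proof of Theorem C

To apply Bousseau's theorem we must compare absolute and logarithmic invariants. Such comparisons appear in [AB, DH] for del Pezzo and Hirzebruch surfaces, and in [DN] for certain $h$-transverse polygons. We prove the general statement that we need. Let $D_i$ be the toric divisors of $S$, in cyclic order, with primitive rays $\rho_i$.

**Proposition 5.1.** *Let $\gamma\neq0$ be nef and suppose $g_0=k+1+K\gamma\ge0$. Assume that no curve of class $\gamma$ through $k$ general points contains a $D_i$ with $D_i^2<0$. Consider the connected genus $a$ invariant with $k$ point insertions and the class $(-1)^{a-g_0}\lambda_{a-g_0}$. It is the same for $S$ as for the pair $(S,\sum D_i)$ with $\gamma D_i$ unlabelled contacts of order one along each $D_i$.*

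*Proof.* Note that $k\ge1$, because $-K\gamma\ge2$.

**The degeneration.** Subdivide each cone $\{x_i\rho_i+x_{i+1}\rho_{i+1}\}$ of the fan along $x_i=1$ and $x_{i+1}=1$. This defines a projective toric degeneration $\mathcal S\to\mathbb A^1$ of $S$, with a morphism to $S$. Its special fibre consists of $S$, a ruled surface over each $D_i$, and a copy of $\mathbb P^1\times\mathbb P^1$ over each fixed point.

Give $\mathcal S$ the log structure of the special fibre alone. It is log smooth over $\mathbb A^1$, and its tropicalization at height one is the union of the unit squares $0\le x_i,x_{i+1}\le1$.

The decomposition theorem [ACGS1] expresses the absolute invariant as a sum over rigid decorated tropical types $\tau$. The coefficient of $[M(\tau)]^{\rm vir}$ is $m_\tau/|\mathrm{Aut}\,\tau|$, where $m_\tau$ is the least scaling factor that makes $\tau$ integral. We impose the point conditions in the open torus of the component $S$, so all markings lie on vertices at the origin.

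Let $\mathcal D_i$ be the closure of $D_i\times\mathbb G_m$. The only irreducible curve in the special fibre that can meet $\mathcal D_i$ negatively is the outer section over $D_i$, whose intersection number is $D_i^2$. By our hypothesis, the curve class at any vertex $v$ of a contributing type therefore has degrees $d_{v,i}\ge0$ on the $\mathcal D_i$. These degrees vanish if $v$ is at the origin. Taking degrees of the divisors of torus characters gives the balancing condition

$$\sum_{e\ni v}u_e+\sum_id_{v,i}\rho_i=0,\tag{9}$$

where the $u_e$ are the outgoing weighted edge vectors.

**The outer subgraphs.** Delete the vertices at the origin. For each remaining connected component $\Gamma$, let $g_\Gamma$ be its total genus and put $d_\Gamma=\sum_{v\in\Gamma,\,i}d_{v,i}$.

Let $f$ be a linear form with $f(\rho_i)\le0$ whenever $d_{v,i}>0$ for some $v\in\Gamma$. Then $f\le0$ on $\Gamma$. Indeed, by (9) a positive maximum would propagate to all adjacent vertices, and eventually to the origin.

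It follows that $d_\Gamma\ge1$, since otherwise $\Gamma$ would map to the origin. If $d_\Gamma=1$, then $\Gamma$ lies on one segment $[0,\rho_i]$. By (9) it is joined to the origin by a single edge, of weight one. Rigidity then forces $\Gamma$ to be a single vertex at $\rho_i$, carrying the fibre class.

**A dimension count.** Split $\tau$ along the edges meeting the origin. Let $M'$ and $M''$ be the products of the spaces of punctured maps for the central vertices and for the graphs $\Gamma$, respectively. Let $\mathfrak M',\mathfrak M'',\mathfrak M(\tau)$ be the corresponding evaluation stacks of maps to the Artin fan. The splitting theorem [ACGS2, §5] says that $\mathfrak M(\tau)\to\mathfrak M'\times\mathfrak M''$ is finite and representable, and that

$$M(\tau)=\mathfrak M(\tau)\times_{\mathfrak M'\times\mathfrak M''}(M'\times M''),$$

compatibly with the relative obstruction theories. The stack $\mathfrak M'$ is reduced and pure-dimensional [ACGS2, Prop. 3.30]. The factors of $M'$, with their virtual classes, are spaces of ordinary log maps to $(S,\sum D_i)$ [Gr, §6].

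Put $W=\mathfrak M(\tau)\times_{\mathfrak M''}M''$. It carries a virtual class, and $p:W\to\mathfrak M'$ is proper and of Deligne–Mumford type. The total Chern class of the Hodge bundle factors as $c(\mathbb E')c(\mathbb E'')$, where $\mathbb E''$ has rank $\sum g_\Gamma$. Virtual pullback commutes with proper pushforward (see [BS, App. B] for pushforward on such stacks). So the pushforward of $c_j(\mathbb E'')\cap[M(\tau)]^{\rm vir}$ to $M'$ is the virtual pullback of

$$p_*\big(c_j(\mathbb E'')\cap[W]^{\rm vir}\big).\tag{10}$$

We have $\operatorname{vdim}M(\tau)=a-1+k+\sum d_\Gamma$. A central vertex of genus $g_v$ with $n_v$ legs, including markings, has virtual dimension $g_v-1+n_v$. Hence the cycle (10) has dimension

$$\dim\mathfrak M'+\sum_\Gamma(g_\Gamma-1+d_\Gamma)-j.$$

It therefore vanishes unless every $d_\Gamma=1$ and $j=\sum g_\Gamma$.

**The remaining types.** Now $\tau$ is a star with $\gamma D_i$ leaves at $\rho_i$, and (10) has top dimension. We compute its coefficients on the dense open set where the central curve is smooth and meets the boundary transversally, away from the corners. There the gluing is along a smooth divisor with contact order one, so it is unique [KLR].

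Each leaf maps to a fixed fibre with trivial normal bundle, which contributes $(-1)^{g_\Gamma}\lambda_{g_\Gamma}$ to the virtual class. As for the bivalent vertices in [Bou], the factor from the leaf is

$$\int_{[\overline M_{g_\Gamma}(\mathbb P^1/0,\,1)]^{\rm vir}}\lambda_{g_\Gamma}^2.$$

This is $1$ for $g_\Gamma=0$, and otherwise it is $0$ by Mumford's relation. The one surviving type has $m_\tau=1$ and $|\mathrm{Aut}\,\tau|=\prod(\gamma D_i)!$. Its contribution is the stated logarithmic invariant. ∎

Bousseau's theorem [Bou], together with birational invariance [AW], says that these logarithmic invariants, summed against $u^{2a-2-K\gamma}$, give the connected refined tropical count at $y=e^{iu}$ times $(2\sin\frac u2)^{2g_0-2-K\gamma}$.

Both $\mathrm{GW}_a$ and $N^\delta_{\rm trop}$ are sums, over distributions of the class and the points among connected components, of products of connected invariants. A distribution contributes to either sum only if each part is realized by a curve through its points and has $g_0\ge0$.

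Each general point condition lowers the dimension of any closed subset of $|L|$. So no member of $|L|$ through all the points contains a negative toric divisor. Hence each part of a contributing distribution is nef and satisfies the hypothesis of Proposition 5.1. Multiplying and summing gives

$$\sum_a\mathrm{GW}_a\,u^{2a-2-LK}=N^\delta_{\rm trop}(e^{iu})\big(2\sin\tfrac u2\big)^{L^2-2\delta}.$$

Theorem C now follows from Theorem B. ∎

## 6. A matrix integral

Put $\eta=y-2+y^{-1}$. For positive integers $N,\beta$, let $\mathcal W(N,\beta,m,\eta)$ be the formal Laplace expansion at $\sigma=0$, as $m\to\infty$, of

$$\frac{\displaystyle\int\prod_{i=1}^Ne^{-m(e^{\sigma_i}-1-\sigma_i)}\prod_{i<j}\Big(\frac{4\sinh^2\frac{\sigma_i-\sigma_j}2}{1-4\eta^{-1}\sinh^2\frac{\sigma_i-\sigma_j}2}\Big)^\beta d\sigma}{\displaystyle\int\prod_{i=1}^Ne^{-m\sigma_i^2/2}\prod_{i<j}(\sigma_i-\sigma_j)^{2\beta}\,d\sigma}.$$

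Integration by parts shows that the Gaussian moments of power sums are polynomial in $N$ and $\beta$. So $\mathcal W\in\mathbb Q[N,\beta,\eta^{-1}][[m^{-1}]]$.

**Proposition 6.1.** *Let $S$ be toric. At a fixed point $P$, let $\varepsilon_1,\varepsilon_2$ be the tangent weights and $l$ the weight of $L$. Then, in the nonequivariant limit,*

$$\sum_\delta\bar N^\delta\Big(\frac h{m\eta}\Big)^\delta=\prod_P\mathcal W\Big(\frac{h+l}{\varepsilon_2},-\frac{\varepsilon_2}{\varepsilon_1},\frac m{\varepsilon_1},\eta\Big).$$

*Proof.* By Proposition 2.2,

$$\frac{\mathcal F(z,w)}{\mathcal F(z,0)}=\sum_\lambda w^{|\lambda|}\operatorname{Exp}\Big[\Big(1-\frac z{t_1t_2}\Big)Q_\lambda\Big].\tag{11}$$

Specialize to $t_1=p$, $t_2=p^{-\beta}$, $x=t_2^N$, $z=p^m$ and $w=y$, with $0<p<1$. No denominator vanishes. As $p\to1$, the right side tends coefficientwise to the local factor $\mathcal Y_{\rm loc}$ in the localization formula for $\mathcal Y(y,h/m)$, evaluated at $(\varepsilon_1,\varepsilon_2,h+l)=(1,-\beta,-\beta N)$.

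We compute the left side from (4). Only partitions with at most $N$ rows contribute. Put $n_i=\lambda_i+\beta(N-i)$ and $U=\sum_ip^{n_i}$. Then $A_\lambda=x(1-(1-p^\beta)U)$, so

$$\frac{(A_\lambda-x)A_\lambda^*}M=\frac{p^\beta U+(1-p^\beta)UU^*}{1-p}.$$

By (3), up to a factor independent of $\lambda$, the weight $z^{|\lambda|}\operatorname{Exp}[Q_\lambda]$ equals

$$\prod_ip^{mn_i}(p^{n_i+1};p)_\infty\prod_{i\ne j}\prod_{b=0}^{\beta-1}(1-p^{n_i-n_j-b}).$$

This is symmetric in the $n_i$ and vanishes if $|n_i-n_j|<\beta$ for some $i\neq j$. We may therefore sum over all of $\mathbb Z_{\ge0}^N$.

Put $v_i=p^{n_i}/(1-p)$. The factor $(p^{n_i+1};p)_\infty$ tends to $e^{-v_i}$ and is bounded by $e^{-pv_i}$. At each order in $y$, and for $m$ large, the sums are Riemann sums and dominated convergence gives

$$\mathcal Y_{\rm loc}=\Big\langle e^{y\sum v_i}\prod_{i,j}(1-yv_i/v_j)^{-\beta}\Big\rangle.$$

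The expectation is for the Laguerre weight $\prod_{i\ne j}|1-v_i/v_j|^\beta\prod_iv_i^{m-1}e^{-v_i}$ on $\mathbb R_{>0}^N$. Rescale $v$ to absorb $e^{y\sum v_i}$, and then put $v_i=me^{\sigma_i}$. Expansion at $m=\infty$ gives

$$\mathcal Y_{\rm loc}=(1-y)^{-Nm-\beta N^2}\,\frac{\mathcal W(N,\beta,m,\eta)}{\mathcal W(N,\beta,m,\infty)}.\tag{12}$$

The coefficients on both sides are rational in $N,\beta$. So (12) holds identically, and by homogeneity it applies at every fixed point. The product over $P$ of the powers of $1-y$ is $(1-y)^{L^2}$.

By the Laguerre–Selberg formula, $\mathcal W(N,\beta,m,\infty)$ is the Stirling series of $\prod_{j=0}^{N-1}\Gamma(m-j\beta)$. By the generating function of the Bernoulli polynomials, its logarithm at $P$ is

$$\sum_{b\ge1}\frac{(-1)^{b+1}(b-1)!}{m^b}\operatorname*{Coeff}_{\zeta^b}\frac{e^{(h+l)\zeta}-1}{(e^{\varepsilon_1\zeta}-1)(e^{\varepsilon_2\zeta}-1)}.$$

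Summed over $P$, the last fraction has nonequivariant limit $e^{h\zeta}\chi(L^{-1})-\chi(\mathcal O_S)$. The product of the denominators in (12) is thus $(1+h/m)^{\chi(L^{-1})}$. Now apply (7). ∎

## 7. Proof of Theorem D

Take $0<u\le\pi$, so that $\eta=-4\sin^2\frac u2$. Put $\alpha=\beta N/m$. We will show that, coefficientwise in $\alpha$,

$$\log\mathcal W=\beta N^2f_0+(\beta-1)Nf_1+\frac{(\beta-1)^2}\beta f_2+f_3+O(N^{-1}),\tag{13}$$

where the $f_i$ depend only on $\alpha$ and $y$.

The coefficients of $\log\mathcal W$ are Laurent polynomials in $N$ and $\beta$, so we may substitute (13) into Proposition 6.1. Let the equivariant parameters tend to zero along a generic ray. The error term disappears, and localization on $S$ gives

$$\log\sum_\delta\bar N^\delta t^\delta=-\tfrac12L^2\,\partial_\alpha^2(\alpha^2f_0)+LK\,\partial_\alpha(\alpha f_1)-K^2f_2+c_2f_3,\qquad\alpha=4t\sin^2\tfrac u2 .$$

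The Chern numbers of toric pairs span $\mathbb Q^4$. Comparison with (2) therefore gives

$$\log B_2=\partial_\alpha(\alpha f_1)+\tfrac12\log\frac tq,\qquad \log B_1=-f_2-\tfrac1{12}\log\frac tq+\tfrac1{24}\log\frac{\widetilde\Delta\,Dt}{q^2}.\tag{14}$$

It remains to prove (13) and to compute $f_1$ and $f_2$. The elliptic parametrization below follows the solution of Hoppe's matrix model in [KKN]. The change of variables follows Shcherbina [Sh].

### 7.1. Potential theory

Up to a constant, the pair interaction in $\mathcal W$ is $\prod_{i\ne j}e^{\beta k(\sigma_i-\sigma_j)}$, where

$$k(\sigma)=\log\Big|\frac{e^\sigma-1}{e^\sigma-y}\Big|.$$

Write $k\nu$ for the convolution of $k$ with a measure $\nu$. Let $\vartheta(\varphi)=\prod_{n\ge1}(1-q^{n-1/2}e^{i\varphi})(1-q^{n-1/2}e^{-i\varphi})$, so that $E=\vartheta'/\vartheta$. Put

$$v(\varphi)=\frac{\vartheta(\varphi+u/2)}{\vartheta(\varphi-u/2)},\qquad\sigma(\varphi)=\log v(\varphi)=4r\sin\tfrac u2\;X(\varphi).$$

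Let $I=\sigma(\mathbb R)$, $J=e^I$ and $H=\log(1/q)$. We have $v(\varphi+iH)=y^{-1}v(\varphi)$, and $v$ has one pole in the annulus $0<\operatorname{Im}\varphi<H$. By the argument principle, $v$ maps this annulus biholomorphically onto $\mathbb P^1\setminus(J\cup y^{-1}J)$.

Let $\Lambda$ be the Fourier multiplier with $\Lambda_0=2/H$ and $\Lambda_n=n(1+q^n)/(1-q^n)$ for $n\ne0$.

**Lemma 7.1.** *If $\nu$ is a finite signed measure on $I$ and $f=k\nu$, then, as distributions,*

$$\nu=-\sigma_*\big(\Lambda(f\circ\sigma)\,d\varphi/2\pi\big).$$

*Conversely, if $f$ is analytic on $I$, this formula defines a measure with $k\nu=f$.*

*Proof.* The function $\int\log|(v-e^{\sigma})/(v-y^{-1}e^{\sigma})|\,d\nu(\sigma)$ is harmonic off the slits. It equals $f$ on $J$ and $-f$ on $y^{-1}J$. On the annulus, at height $b$, its Fourier modes are therefore those of $f\circ\sigma$ multiplied by $\sinh(n(H/2-b))/\sinh(nH/2)$, or by $1-2b/H$ when $n=0$. Green's formula recovers $2\pi\nu$ as the pushforward of the derivative in $b$ at $b=0$. This is the stated formula.

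Conversely, the harmonic function with boundary values $\pm f$ has the same distributional Laplacian on $\mathbb P^1$ as the potential of the stated measure. The two differ by a constant. Both are odd under $v\mapsto y^{-1}\bar v$, so they agree. ∎

We use two consequences. First, $\rho_1=\sigma_*(d\varphi/2\pi)$ is the unique measure of mass one on $I$ with constant potential. Second, let $\nu_f$ be the solution of mass zero of $-2k\nu_f=f+\mathrm{const}$. Then

$$C(f,\tilde f):=\int\tilde f\,d\nu_f=\tfrac12\sum_{n\ne0}\Lambda_n\,(f\circ\sigma)_n\,(\tilde f\circ\sigma)_{-n}.\tag{15}$$

### 7.2. The equilibrium measure

Put $F(\varphi)=-E(\varphi-u/2)$ and $\hat\rho=\sigma_*(F\sigma'\,d\varphi/2\pi)$. Its density is

$$\hat\rho(\sigma(\varphi))=\frac{|F(\varphi)-F(\iota\varphi)|}{2\pi}=\frac{r\sin(u/2)}\pi|Y(\varphi)|.\tag{16}$$

By Parseval's identity, its mass is $4t\sin^2\frac u2=\alpha$.

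**Lemma 7.2.** *On $I$ we have $2(k\hat\rho)'=ce^\sigma-1$, where $c=\alpha/\int e^\sigma d\hat\rho$.*

*Proof.* Let

$$G(v)=\int\Big(\frac v{v-e^\sigma}-\frac v{v-y^{-1}e^\sigma}\Big)d\hat\rho(\sigma),$$

and regard $F$ as a function on the slit sphere. We have $F(\varphi+iH)=F(\varphi)+i$. By (16), the jumps of $G$ and $iF$ cancel on both slits. Both functions are bounded near the slits, and the only pole of $G+iF$ is a simple one at $\infty$. So $G+iF=c_1v+c_2$.

Taking real parts on the two slits gives

$$(k\hat\rho)'=e^\sigma\operatorname{Re}c_1+\operatorname{Re}c_2,\qquad-(k\hat\rho)'-1=e^\sigma\operatorname{Re}(c_1/y)+\operatorname{Re}c_2.$$

Adding these shows that $\operatorname{Re}c_2=-\frac12$. The value of $c$ follows from $\int(k\hat\rho)'\,d\hat\rho=0$, which holds because $k$ is even. ∎

From now on replace $\sigma(\varphi)$ by $\sigma(\varphi)+\log c$. Lemma 7.1 is unaffected, and $2k\hat\rho=e^\sigma-\sigma+\mathrm{const}$ on $I$. Differentiating in $\alpha$ shows that $\partial_\alpha\hat\rho$ has constant potential. It has mass one, so

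$$\partial_\alpha\hat\rho=\rho_1.\tag{17}$$

Write $I=[b_-,b_+]$ and $a_\pm=|F'(\pm\varphi_0)|=r\sin\frac u2\,|Y'(\pm\varphi_0)|$. Comparing the inverse square root singularities in (17) gives $\pm a_\pm\,\partial_\alpha b_\pm=1$. The heat equation for $\vartheta$ gives $D(b_+-b_-)=|\sigma''(\varphi_0)|=a_++a_-$. Hence $a_+a_-=D\alpha$, that is,

$$|Y'(\varphi_0)Y'(-\varphi_0)|=4\,Dt/q.\tag{18}$$

### 7.3. The expansion in $N$

Let $\rho_0=\sqrt{4-\xi^2}\,d\xi/2\pi$. Let $T:[-2,2]\to I$ be the increasing map carrying $\rho_0$ to $\hat\rho/\alpha$. The function $Y=2\cos\varphi+O(r)$ is odd under $\iota$. So the density (16) is a positive analytic multiple of $\sqrt{(\sigma-b_-)(b_+-\sigma)}$. It follows that

$$T/\sqrt\alpha=\xi+\sum_{j\ge1}r^jT_j(\xi)$$

is analytic in $(\xi,r)$ near $[-2,2]\times\{0\}$. Put

$$R(\xi,\xi')=k(T\xi-T\xi')-\log(\sqrt t\,|\xi-\xi'|),\qquad R_\Delta(\xi)=R(\xi,\xi)=\log(T'(\xi)/\sqrt\alpha).$$

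Both are analytic and $O(r)$. Subtracting the equilibrium equations of the two measures gives

$$2\int R(\xi,\xi')\,d\rho_0(\xi')-\frac{e^{T\xi}-1-T\xi}\alpha+\frac{\xi^2}2=\mathrm{const}.\tag{19}$$

Each $T_j$ is a polynomial. Indeed, by induction, (19) says that

$$2\int\frac{T_j(\xi)-T_j(\xi')}{\xi-\xi'}\,d\rho_0(\xi')-\xi T_j(\xi)$$

is a polynomial. With $\xi=2\cos\theta$, this operator sends $\sin n\theta/\sin\theta$ to $-2\cos n\theta$. So the Chebyshev expansion of $T_j$ is finite.

We may therefore substitute $\sigma_i=T(\xi_i)$ in the formal integral defining $\mathcal W$. Put $\Xi=\sum_i\delta_{\xi_i}-N\rho_0$. By (19), the terms of order $N$ that are linear in $\Xi$ cancel. We obtain

$$\mathcal W=e^{\beta N^2f_0+(\beta-1)Nf_1}\big\langle e^{\beta R(\Xi,\Xi)+(1-\beta)\Xi(R_\Delta)}\big\rangle,\qquad f_1=-\int R_\Delta\,d\rho_0,$$

where $f_0$ does not depend on $N$ or $\beta$. The expectation is for the Gaussian weight $\prod_{i<j}(\xi_i-\xi_j)^{2\beta}e^{-\beta N\sum\xi_i^2/2}$.

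We use the central limit theorem for this ensemble [J, DE]. On polynomial test functions, $\Xi$ converges with all joint moments to a Gaussian field of mean $(\beta^{-1}-1)\nu_0$ and covariance $C_0/\beta$. Here

$$\nu_0=\tfrac14(\delta_2+\delta_{-2})-\frac{d\xi}{2\pi\sqrt{4-\xi^2}},$$

and $C_0$ is the inverse of the kernel $-2\log|\xi-\xi'|$ on measures of mass zero.

Each order in $r$ involves only finitely many moments, so we may complete the square in the limiting Gaussian integral. The quadratic term changes the inverse covariance to $-2\beta(\log|\xi-\xi'|+R)$, which is $-2\beta k$ on measures of mass zero. The new covariance is therefore $C/\beta$, with $C$ as in (15); the formal and analytic inverses agree by uniqueness at each order in $r$. The determinant is independent of $\beta$ and defines $f_3$. This proves (13), with

$$f_2=R(\nu_0,\nu_0)+\nu_0(R_\Delta)+\tfrac12C(\psi,\psi),\qquad\psi=2R\nu_0+R_\Delta.\tag{20}$$

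### 7.4. The series $B_2$

By the definition of $T$,

$$\alpha f_1=\int\hat\rho\log\hat\rho\,d\sigma-\tfrac12\alpha\log\alpha+\mathrm{const}\cdot\alpha.$$

Differentiating and using (16) and (17) gives

$$\partial_\alpha(\alpha f_1)=\ell_0-\tfrac12\log(t/q)+\mathrm{const}.$$

The constant is zero, as one sees at $r=0$. By (14), $\log B_2=\ell_0$.

### 7.5. The series $B_1$

Define an analytic coordinate $\theta(\varphi)$ on the circle by $T(2\cos\theta)=\sigma(\varphi)$, and regard all functions as functions of $\varphi$. Put $\ell=\log|Y|$, $\nu=T_*\nu_0$ and $\phi=2k\nu$. Since $2\int\log|\xi-\xi'|\,d\nu_0(\xi')=\log|2\sin\theta|$, we have

$$\phi=2R\nu_0+\log|2\sin\theta|.$$

Also $R_\Delta=\log|2\sin\theta|-\ell+\mathrm{const}$. Hence $\ell=\phi-\psi+\mathrm{const}$.

Write $\Sigma(f)=\sum_{n\ge1}(\Lambda_n|f_n|^2-\frac1{2n})$, where $f_n$ now denotes a Fourier coefficient. Lemma 7.1 gives $C(\phi,\psi)=-\nu_0(\psi)$, so

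$$\Sigma(\ell)=\Sigma(\phi)+2\nu_0(\psi)+C(\psi,\psi).\tag{21}$$

We compute $\Sigma(\phi)$. The function $\phi$ equals $\log|e^{i\varphi}-e^{i\varphi_0}|+\log|e^{i\varphi}-e^{-i\varphi_0}|$ plus an analytic function. Therefore

$$\tilde\nu:=-\tfrac12\Lambda\phi\,\frac{d\varphi}{2\pi}=\tfrac14(\delta_{\varphi_0}+\delta_{-\varphi_0})+\text{a smooth measure},$$

and $\sigma_*\tilde\nu=\nu$ by Lemma 7.1. Let $P_\epsilon$ be the Fourier multiplier $e^{-|n|\epsilon}$. Abel summation gives

$$\Sigma(\phi)=\lim_{\epsilon\to0}\big(-\tilde\nu(P_\epsilon\phi)+\tfrac12\log\epsilon\big).$$

At the two atoms,

$$P_\epsilon\phi(\pm\varphi_0)=\log\epsilon+2R\nu_0(\pm2)+\log|2\theta'(\pm\varphi_0)|+o(1).$$

The function $\log|2\sin\theta|$ integrates to zero against the continuous part of $\nu_0$. Thus

$$\Sigma(\phi)=-2R(\nu_0,\nu_0)-\tfrac14\log|4\theta'(\varphi_0)\theta'(-\varphi_0)|.$$

Combining this with (20) and (21) gives

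$$f_2=\tfrac12\Sigma(\ell)+\tfrac14\log2+\tfrac18\log|\theta'(\varphi_0)\theta'(-\varphi_0)|.$$

The identity $T_*\rho_0=\hat\rho/\alpha$ reads $2\sin^2\theta\,|\theta'|=(q/t)|YX'|$. At $\pm\varphi_0$ it gives $|\theta'|^3=q|Y'X''|/2t$. Using (18), we obtain

$$f_2=\tfrac12\Sigma(\ell)+\tfrac14\log2+\tfrac1{12}\log|X''(\varphi_0)|+\tfrac1{24}\log\frac{Dt}q-\tfrac1{12}\log\frac tq.$$

Substitution in (14) gives the formula for $B_1$.

### 7.6. Convergence and the case $y=1$

We have $F=\frac12\sigma'-2rX+O(ru^2)$ and $X\circ\iota=X$. So $Y$ is analytic at $u=0$, with the value stated in the introduction.

Write $Y=2(\cos\varphi-\cos\varphi_0)e^{\kappa(\varphi)}$, where $\kappa$ is analytic in $(\varphi,r,u)$. Then $\ell_0=\kappa_0$ and $\ell_n=\kappa_n-\cos(n\varphi_0)/n$ for $n\ge1$. Apart from

$$\sum_{n\ge1}\frac{\cos2n\varphi_0}{2n}=-\tfrac12\log(2\sin\varphi_0),$$

all terms of $\Sigma(\ell)$ decay exponentially. Both formulas in Theorem D are therefore analytic in $(r,u)$ near $\{0\}\times[0,\pi]$. Their Taylor coefficients in $r$ agree with those of $B_1,B_2$ for $u>0$, and by continuity for $u=0$. This completes the proof of Theorem D. ∎

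## References

- [AB] H. Argüz, P. Bousseau, *BPS polynomials and Welschinger invariants*, arXiv:2506.02770.
- [ACGS1] D. Abramovich, Q. Chen, M. Gross, B. Siebert, *Decomposition of degenerate Gromov–Witten invariants*, Compos. Math. 156 (2020).
- [ACGS2] D. Abramovich, Q. Chen, M. Gross, B. Siebert, *Punctured logarithmic maps*, Mem. Eur. Math. Soc. 15 (2025).
- [AW] D. Abramovich, J. Wise, *Birational invariance in logarithmic Gromov–Witten theory*, Compos. Math. 154 (2018).
- [BD] F. Bastianelli, T. Dedieu, *The Göttsche conjecture and the Göttsche–Yau–Zaslow formula*, arXiv:2611.20847.
- [BG] F. Block, L. Göttsche, *Refined curve counting with tropical geometry*, Compos. Math. 152 (2016).
- [Bou] P. Bousseau, *Tropical refined curve counting from higher genera and lambda classes*, Invent. Math. 215 (2019).
- [BS] Y. Bae, J. Schmitt, *Chow rings of stacks of prestable curves I*, with an appendix joint with J. Skowera, Forum Math. Sigma 10 (2022).
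- [DE] I. Dumitriu, A. Edelman, *Global spectrum fluctuations for the β-Hermite and β-Laguerre ensembles via matrix models*, J. Math. Phys. 47 (2006).
- [DH] Y. Ding, J. Hu, *Refined floor diagrams relative to a conic and Caporaso–Harris type formula*, arXiv:2509.06004.
- [DN] Y. Ding, D. Ni, *Universal polynomials for Gromov–Witten invariants on toric surfaces*, arXiv:2610.35122.
- [EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. 10 (2001).
- [GHT] A. Garsia, M. Haiman, G. Tesler, *Explicit plethystic formulas for Macdonald q,t-Kostka coefficients*, Sém. Lothar. Combin. 42 (1999).
- [GK] L. Göttsche, B. Kikwai, *Refined node polynomials via long edge graphs*, arXiv:1511.02726.
- [GM] L. Göttsche, A. Mellit, *Refined Verlinde and Segre formula for Hilbert schemes*, arXiv:2210.01059.
- [Gö] L. Göttsche, *A conjectural generating function for numbers of curves on surfaces*, Comm. Math. Phys. 196 (1998).
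- [Gr] M. Gross, *Remarks on gluing punctured logarithmic maps*, arXiv:2306.02661.
- [GS1] L. Göttsche, V. Shende, *Refined curve counting on complex surfaces*, Geom. Topol. 18 (2014).
- [GS2] L. Göttsche, V. Shende, *The χ₋ᵧ-genera of relative Hilbert schemes for linear systems on Abelian and K3 surfaces*, Algebr. Geom. 2 (2015).
- [J] K. Johansson, *On fluctuations of eigenvalues of random Hermitian matrices*, Duke Math. J. 91 (1998).
- [KKN] V. Kazakov, I. Kostov, N. Nekrasov, *D-particles, matrix integrals and KP hierarchy*, Nucl. Phys. B 557 (1999).
- [Kl] S. Kleiman, *Curve counting à la Göttsche*, arXiv:1302.1439.
- [KLR] B. Kim, H. Lho, H. Ruddat, *The degeneration formula for stable log maps*, Manuscripta Math. 170 (2023).
- [KST] M. Kool, V. Shende, R. Thomas, *A short proof of the Göttsche conjecture*, Geom. Topol. 15 (2011).
- [KT] M. Kool, R. Thomas, *Reduced classes and curve counting on surfaces I, II*, Algebr. Geom. 1 (2014).
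- [LO] F. Liu, B. Osserman, *Severi degrees on toric surfaces*, J. Reine Angew. Math. 739 (2018).
- [MOOP] D. Maulik, A. Oblomkov, A. Okounkov, R. Pandharipande, *Gromov–Witten/Donaldson–Thomas correspondence for toric 3-folds*, Invent. Math. 186 (2011).
- [MPT] D. Maulik, R. Pandharipande, R. Thomas, *Curves on K3 surfaces and modular forms*, J. Topol. 3 (2010).
- [MR] D. Maulik, D. Ranganathan, *The GW/PT conjectures for toric pairs*, arXiv:2603.07772.
- [NO] N. Nekrasov, A. Okounkov, *Membranes and sheaves*, Algebr. Geom. 3 (2016).
- [NPS] J. Nicaise, S. Payne, F. Schroeter, *Tropical refined curve counting via motivic integration*, Geom. Topol. 22 (2018).
- [PT] R. Pandharipande, R. Thomas, *Stable pairs and BPS invariants*, J. Amer. Math. Soc. 23 (2010).
- [Sh] M. Shcherbina, *Change of variables as a method to study general β-models: bulk universality*, J. Math. Phys. 55 (2014).
- [Tz] Y.-J. Tzeng, *A proof of the Göttsche–Yau–Zaslow formula*, J. Differential Geom. 90 (2012).
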